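\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\E}{\mathcal E}
\newcommand{\bi}{\mathbf i}
\newcommand{\Mbar}{\overline M}
\newcommand{\V}{V\!\!W}
\newcommand{\lra}[1]{\langle #1\rangle}
\DeclareMathOperator{\W}{W}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{Nm}
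\DeclareMathOperator{\Wel}{Wel}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Jac}{Jac}

\begin{document}

\title{Welschinger--Witt invariants in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Brugallé, Rau and Wickelgren expressed the quadratic Gromov--Witten invariants of rational del Pezzo surfaces of degree at least 6 in terms of Welschinger invariants, in characteristic different from 2 and 3. We construct a quadratic count of rational curves over $\Z$ and prove their formula over every field, for any number of blown-up points, and for curves with arbitrary singularities. In characteristic 2 the formula splits into two identities of quadratic forms. One determines the Arf data of the nodes. The other determines the second trace form of the étale algebra of the curves, in which the curves carry no weight at all.
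\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We show that signed counts of real rational curves control the arithmetic of rational plane curves over every field, including those of characteristic 2 and 3.

Welschinger \cite{Wel} obtained an invariant count of real rational curves by giving each curve a sign determined by its solitary nodes. Over a field $k$, the sign of a nodal curve $C$ with field of definition $k(C)$ is replaced by its \emph{mass} $\mu(C)$, the discriminant of the étale $k(C)$-algebra of branches at the nodes. Kass, Levine, Solomon and Wickelgren \cite{KLSW1,KLSW2}, see also \cite{Lev}, study the sum
\begin{equation}\label{eq:sum}
\sum_C \Tr_{k(C)/k}\lra{\mu(C)}
\end{equation}
over the rational curves of a given class through general points. They prove its invariance on $\A^1$-connected del Pezzo surfaces over perfect fields of characteristic not 2 or 3, with restrictions in degree at most 3.

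Brugallé, Rau and Wickelgren \cite{BRW} assemble the Welschinger invariants of the blow-ups of $\P^2$ into Witt invariants of étale algebras, the \emph{Welschinger--Witt invariants} $\V$. They conjecture that $\V$ computes \eqref{eq:sum} for at most six blown-up points, and prove it for at most three \cite[Conjecture 1.2, Theorem 1.3]{BRW}. Their proof uses a tropical computation and the quadratic Abramovich--Bertram formula of \cite{BW}; the latter paper also announces a computation for cubic surfaces with rational point constraints. They ask whether characteristic 2 and 3 can be covered, and whether $\V$ counts curves when the number of blown-up points is arbitrary. We answer both questions.

\medskip
We treat blown-up and interpolated points on the same footing. A \emph{type} $\tau$ consists of a degree $d\ge1$ and pairs $(n_j,a_j)_{0\le j\le r}$, with $a_j\ge1$ and
\[
n:=\sum_j n_ja_j=3d-1.
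\]
A \emph{configuration} of type $\tau$ over $k$ is a disjoint union $Z=\bigsqcup Z_j\subset\P^2_k$, where $Z_j=\Spec A_j$ is étale of degree $n_j$. Let $Y$ be the blow-up of $\P^2_k$ along $Z$, with exceptional divisor $E=\sum E_j$, and let $D=dL-\sum a_jE_j$, where $L$ is the class of a line. Then $-K_Y\cdot D=1$. Interpolated points are points of multiplicity $a_j=1$.

We call $Z$ \emph{admissible} if, over $\overline k$, every genus 0 stable map to $Y$ of class $D$ has an irreducible source. The curves may have any singularities, and their moduli scheme may be non-reduced. General configurations are admissible in every characteristic. We call $Z$ \emph{nodal} if in addition all these curves are nodal and meet $E$ transversally at smooth points.

To each admissible configuration, over any base, we attach a non-degenerate symmetric bilinear form $Q(Z)$. Over a field it is a sum of local degrees, one for each curve, and it equals \eqref{eq:sum} when $Z$ is nodal. On the other side, we write
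\begin{equation}\label{eq:VW}
\V_\tau(A_0,\dots,A_r)=\sum_{\bi}c_{\bi}\Tr(A^{(\bi)}),\qquad A^{(\bi)}=\bigotimes_jA_j^{(i_j)},
\end{equation}
where $A^{(i)}$ is the étale algebra of $i$-element subsets of $\Spec A$, and the integers $c_\bi$ are determined by Welschinger invariants. This expression makes sense in the Witt ring $\W(k)$ of symmetric bilinear forms of any field. Let $N_\tau$ be the complex Gromov--Witten invariant of $D$, and $w_\tau$ its Welschinger invariant when all points are real.

\begin{thm}\label{thm:main}
Let $k$ be any field and $Z$ an admissible configuration of any type $\tau$ over $k$. Then $Q(Z)$ has rank $N_\tau$, and
\[
Q(Z)=\V_\tau(A_0,\dots,A_r)\in\W(k).
\]
\end{thm}

\begin{cor}\label{cor:dP}
Let $X$ be a del Pezzo surface of any degree over any field $k$, obtained by blowing up étale subschemes $\Spec A_1,\dots,\Spec A_r$ of $\P^2_k$. Let $D_X=dL-\sum_{j\ge1}a_jE_j$ with $a_j\ge0$, and let $A_0$ be étale of degree $-K_X\cdot D_X-1$. The count of rational curves of class $D_X$ through the generic $A_0$-point of $X$ is defined, comes from $\W(k)$, and equals the Welschinger--Witt invariant. In particular \cite[Conjecture 1.2]{BRW} holds.
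\end{cor}

In characteristic 2 the sum \eqref{eq:sum} only records the number of curves, and the arithmetic is carried by the Witt group $\W_q(k)$ of nonsingular quadratic forms. For a nodal configuration $Z$, let $B_Z=\prod_Ck(C)$ be the étale algebra of the curves. The signs of the permutations of the branches define a quadratic étale extension $\widetilde B_Z$ of $B_Z$. Its Artin--Schreier class at $C$ is the sum of the traces of the Arf invariants of the tangent cones at the nodes.

For an étale algebra $A$ of even degree, let $\Tr_2(A)\in\W_q(k)$ be the class of the second coefficient of the characteristic polynomial \cite{BM}, minus the same class for the split algebra of that degree. In odd degree put $\Tr_2(A)=\Tr_2(A\times k)$. Write $[1,1]$ for the form $x^2+xy+y^2$.

\begin{thm}\label{thm:two}
Let $Z$ be a nodal configuration of type $\tau$ over a field $k$ of characteristic 2. Then $4$ divides $N_\tau-w_\tau$, and in $\W_q(k)$ one has
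\begin{align*}
\tr_{B_Z/k}\circ\Nm_{\widetilde B_Z/B_Z}&=\frac{N_\tau-w_\tau}{4}\,[1,1],\\
\Tr_2(B_Z)&=\frac{N_\tau-w_\tau}{4}\,[1,1]+\sum_\bi c_\bi\Tr_2(A^{(\bi)}).
\end{align*}
\end{thm}

Thus the nodes and the unweighted curves give two separate invariants. This has no real analogue: the number of real rational cubics through 8 real points depends on the points.

We prove that general configurations are nodal in every characteristic when at most seven geometric points have multiplicity greater than 2 (Proposition \ref{prop:nodal}). This covers every class on a general del Pezzo blow-up of degree at least 2, together with any number of additional double points. We do not prove this for the other types, and for them Theorem \ref{thm:two} applies only to whatever nodal configurations exist. Theorem \ref{thm:main} does not depend on this question.

\medskip
The proof has three steps. We first extend the double point orientation of \cite{KLSW2} over $\Z$. We then show in characteristic 0 that $Q$ has no residue along any wall. Multiple covers occur on the walls; instead of analysing them, we orient the whole space of stable maps and apply Serre duality to a Koszul complex. Finally we extend the Abramovich--Bertram formula of \cite{BW} to all types by a local perturbation. This reduces the problem to rational points, where the count is unramified at every prime and is therefore an integer. No tropical computation is used.

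\subsection*{Plan of the paper}
Section \ref{sec:witt} collects facts on Witt invariants. The form $Q(Z)$ is constructed in Section \ref{sec:count} and shown to be a Witt invariant in Section \ref{sec:inv}. Section \ref{sec:AB} contains the Abramovich--Bertram formula. We prove Theorem \ref{thm:main} and Corollary \ref{cor:dP} in Section \ref{sec:proof}, and Theorem \ref{thm:two} in Section \ref{sec:two}.

\section{Witt invariants}\label{sec:witt}

\subsection{Specialization}
Until Section \ref{sec:two}, a form is a non-degenerate symmetric bilinear form.

\begin{lemma}\label{lem:spec}
Two forms on a regular integral scheme which have the same Witt class at the generic point have the same Witt class at every point.
\end{lemma}
\begin{proof}
For a discrete valuation ring $R$ with fraction field $K$, the map $\W(R)\to\W(K)$ is injective \cite[IV.3]{MH}. The general case follows by cutting with a regular system of parameters.
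\end{proof}

In particular $\W(k)\to\W(k(x_1,\dots,x_m))$ is injective. In characteristic 0, its image consists of the classes unramified at all codimension 1 points of $\A^m_k$. This follows from Milnor's exact sequence \cite[IX.3]{Lam} by induction on $m$.

\subsection{Welschinger--Witt invariants}
In this subsection fields have characteristic 0. Let $\E_\delta=k[x]/(x^2-\delta)$. An étale algebra is \emph{multiquadratic} if it is $\E_{\delta_1}\times\dots\times\E_{\delta_m}\times k^\epsilon$ with $\epsilon\in\{0,1\}$. We write $t_i=\Tr(\E_{\delta_i})=\lra{2,2\delta_i}$.

A \emph{Witt invariant} assigns a Witt class to each tuple of étale algebras of given degrees, compatibly with field extensions. By a theorem of Serre, it is determined by its values on multiquadratic algebras; see \cite[Theorem 29.1]{GMS} and \cite[Section 2.2]{BRW}. The invariant $\beta_i$ is the one given on these algebras by the $i$-th elementary symmetric polynomial in $t_1,\dots,t_m$.

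By \cite[Theorem 4.3 and (4.1)]{BRW}, there is a unique integral combination $\V_\tau$ of the products $\prod_j\beta_{i_j}(A_j)$ whose signature on every real configuration is the Welschinger invariant $\Wel_Y(D)$. For multiquadratic $A$ we have
\[
\sum_i\Tr(A^{(i)})z^i=(1+z)^\epsilon\prod_{i=1}^m(1+t_iz+z^2)=(1+z)^\epsilon\sum_i\beta_i(A)\,z^i(1+z^2)^{m-i}.
\]
So $(\beta_i)_{i\le m}$ and $(\Tr A^{(i)})_{i\le m}$ differ by a unitriangular integer matrix. This gives the integers $c_\bi$ in \eqref{eq:VW}. We take \eqref{eq:VW} as the definition of $\V_\tau$ over any base.

We need a version of the twisted binomial identity of \cite{BW}. For $B$ étale of degree $2l$, let $B_\delta$ be the étale algebra whose geometric points are the functions from the geometric points of $\Spec B$ to $\{\pm\sqrt\delta\}$ with sum zero.

\begin{lemma}\label{lem:binom}
With $t=\Tr(\E_\delta)$, one has
\[
\lra{\delta^l}\Tr(B_\delta)=\Tr(B^{(l)})+(2-t)\sum_{j\ge1}(-1)^j\Tr(B^{(l+j)}).
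\]
\end{lemma}
\begin{proof}
We may assume $B=\prod_{i=1}^l\E_{\delta_i}$. Then $\Tr(B^{(l+j)})$ is the coefficient $b_j\in\Z[t_1,\dots,t_l]$ of $z^j$ in $\prod(z^{-1}+t_i+z)$.

The functions which are non-constant on each of the $l$ pairs form $\Spec\bigotimes\E_{\delta\delta_i}$. Any other function is determined by its value $v$ on the first pair where it is constant, together with the preimage of $v$. These functions contribute $tc$, where $c=(b_0-\prod t_i)/2\in\Z[t_1,\dots,t_l]$. We have $\lra\delta t=t$ and $\lra\delta\Tr(\E_{\delta\delta_i})=t+t_i-2$. It remains to check that
\[
tc+\prod_i(t+t_i-2)=b_0+(2-t)\sum_{j\ge1}(-1)^jb_j
\]
in $\Z[t,t_1,\dots,t_l]/(t^2-2t)$, that is, for $t=2$ and for $t=0$. The first case is the definition of $c$. The second follows by setting $z=-1$.
\end{proof}

\section{Quadratic counts over the integers}\label{sec:count}

\subsection{Admissible configurations}
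By \emph{generic points} of a surface we mean a geometric generic point of one of its powers. The next lemma uses the classical specialization to points of a cubic.

\begin{lemma}\label{lem:pos}
Let $C$ be a rational curve on a surface $Y$ over an algebraically closed field.
\begin{enumerate}
\item If $Y$ is the blow-up of a del Pezzo surface at generic points, then $-K_Y\cdot C\ge1$.
\item If $Y$ is the blow-up of $\P^2$ at a point, an infinitely near point, and generic points, then $-K_Y\cdot C\ge1$ unless $C$ is the exceptional $(-2)$-curve.
\item If $Y$ is the blow-up of $\P^2$ at the generic point of a hypersurface in $(\P^2)^s$, then $-K_Y\cdot C\ge0$.
\end{enumerate}
\end{lemma}
\begin{proof}
A rational curve specializes to a sum of rational curves. In (1) and (2), let $X$ be the surface before the generic points are blown up. It has a smooth anticanonical curve $\Gamma$; for del Pezzo surfaces in small characteristic see \cite[Theorem 1.4]{KN}. Specialize the points to generic points of $\Gamma$. The strict transform of $\Gamma$ is anticanonical of genus 1, so every rational curve $C'$ has $-K\cdot C'\ge0$.

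If equality holds, the class of $C'$ restricts trivially to $\Gamma$. Since the points are generic on $\Gamma$, the multiplicities of $C'$ at them vanish. So $C'$ comes from a curve of anticanonical degree 0 on $X$. There is none in (1), and only the $(-2)$-curve in (2). This proves (1) and (2).

For (3), it suffices to find a point of the hypersurface consisting of distinct points of a smooth cubic $\Gamma$. Say the hypersurface has degree $e>0$ in the first factor, and fix generic $p_2,\dots,p_s\in\Gamma$. Then it either contains $\Gamma\times\{(p_2,\dots,p_s)\}$ or cuts on it a divisor of class $eL$. Such a divisor cannot be supported on $p_2,\dots,p_s$.
\end{proof}

In case (1), a stable map of anticanonical degree 1 has an irreducible source. So generic configurations are admissible in every characteristic. Blowing up more generic points gives another consequence in cases (1) and (2):
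\begin{equation}\label{eq:dim}
\parbox{0.85\textwidth}{a rational curve of anticanonical degree $m\ge1$ passes through at most $m-1$ generic points, counted with multiplicity, and so moves in a family of dimension at most $m-1$.}
\end{equation}

Configurations of type $\tau$ form an open subscheme of $\prod_j\operatorname{Hilb}^{n_j}(\P^2_\Z)$, which is smooth over $\Z$ and irreducible. The stack of stable maps is proper over it \cite{AO}, so admissibility is an open condition. For an admissible configuration over a scheme $S$, put $M=\Mbar_0(Y,D)$.

\begin{lemma}\label{lem:finite}
The stack $M$ is a finite $S$-scheme.
\end{lemma}
\begin{proof}
Since $-K_Y\cdot D=1$, all maps in $M$ are birational onto their images and have trivial automorphism group schemes. It remains to see that the geometric fibres are finite. A complete curve in a fibre would give a $\P^1$-bundle over a curve dominating $Y$, so $Y$ would have Picard rank at most 2. But if $M\neq\emptyset$, then $a_j\le d$ for all points of $Z$, so $Z$ has at least two geometric points.
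\end{proof}

\subsection{The orientation}
Let $\cN$ be the space of pairs $(g,\Delta)$, where $g\colon C\to\P^2$ is a map of degree $d$ from a smooth curve of genus 0, birational onto its image, and $\Delta\subset C$ is an effective divisor of degree $n$. It is the quotient of an open subset of $\A^{3d+3}\times\P^n$ by a free action of the connected group $(\mathrm{GL}_2\times\mathbb G_m)/\mathbb G_m$. Hence it is smooth over $\Z$ of relative dimension $2n$, with irreducible fibres. Write $T=T_{\P^2}$ and consider the line bundle
\[
\Omega=\omega_{\cN/\Z}\otimes\det H^0(\Delta,g^*T).
\]
An \emph{orientation} of a line bundle is an isomorphism with a square $\cL^{\otimes2}$.

Let $\cN^\circ\subset\cN$ be the open set where $\Delta$ is étale and $g$ is an immersion with pairwise transverse branches. It meets every fibre over $\Z$. Indeed, a chain of $d$ general lines is an unobstructed stable map with nodal image, and its general smoothing is nodal.

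Over $\cN^\circ$, the scheme of ordered pairs of distinct points of $C$ with the same image is finite étale. Let $\mu(g)$ be its discriminant; for a nodal curve this is the mass. The differential $T_\cN\to H^0(\Delta,g^*T)$ of the evaluation map is an isomorphism over $\cN^\circ$, because the twisted normal bundle $N_g(-\Delta)$ has degree $-1$. Its determinant $\Jac$ trivializes $\Omega$ there.

\begin{prop}\label{prop:or}
There is an orientation $\Omega\cong\cL^{\otimes2}$ on $\cN$ for which $\Jac$ has square class $\mu(g)\disc\Delta$ on $\cN^\circ$.
\end{prop}
\begin{proof}
Let $u$ be a rational function representing $\mu(g)\disc\Delta$. As $\cN$ is regular, it suffices to show that $\Jac/u$ has an even divisor. This is clear on $\cN^\circ$, so only the following divisors, all in characteristic 0, remain.

Along the divisor of cuspidal curves, $\Jac$ and $\mu(g)$ both have order 1. Along the divisor of tacnodal curves, they have orders 0 and 2. See \cite[Theorems 1.3 and 1.4]{KLSW2}; the local model at a cusp is $t\mapsto(t^2,t^3-st)$.

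Along the divisor where two points $t_1,t_2$ of $\Delta$ collide, $\disc\Delta$ has order 1. On the cover where the points are ordered, the Jacobian of the evaluation map is a unit times a Vandermonde determinant, so it has order 1 in $t_1-t_2$. The Jacobian of the cover has order 1, and the determinant of $H^0(\Delta,g^*T)\to\bigoplus_iT_{g(t_i)}$ has order 2. So $\Jac$ has order $-2$ in $t_1-t_2$, which means a simple pole on $\cN$.
\end{proof}

Let $Z$ be admissible over $S$. Let $\cN_Z$ be the space of triples $(g,\Delta,\varphi)$, where $\varphi\colon\Delta\to Z$ has degree $a_j$ over $Z_j$. It is étale over $\cN\times S$, since $Z$ is étale. The condition
\begin{equation}\label{eq:eq}
g|_\Delta=\varphi
\end{equation}
is locally given by $2n$ equations with values in $H^0(\Delta,g^*T)$.

A solution has $\Delta\subset g^{-1}(Z)$. Equality is an open condition, and it means that $g$ lifts to a map to $Y$ of class $D$. If the inclusion were strict, we could attach exceptional curves to the strict transform and obtain a reducible stable map of class $D$. So \eqref{eq:eq} defines exactly $M$. By Lemma \ref{lem:finite}, $M$ is a finite flat local complete intersection over $S$, and $\omega_{M/S}\cong\Omega|_M\cong\cL^{\otimes2}|_M$.

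\begin{defi}
The form $Q(Z)$ is the tensor product of the rank one form $\bigotimes_j(\det\Tr A_j)^{\otimes a_j}$ with the duality pairing on the direct image of $\cL|_M$,
\[
\cL|_M\times\cL|_M\to\omega_{M/S}\to\cO_S.
\]
\end{defi}

This pairing is the form of Scheja and Storch \cite{SS}, see also \cite{BaW}. It is non-degenerate and commutes with base change. Over a field it is the sum of the local degrees of \eqref{eq:eq}, and a simple zero contributes the transfer of the class of its Jacobian.

\begin{prop}\label{prop:enum}
If $Z$ is nodal, then $M$ is étale and $Q(Z)$ is the sum \eqref{eq:sum}.
\end{prop}
\begin{proof}
The points of $M$ lie over $\cN^\circ$, so they are simple zeros, with Jacobian $\mu(g)\disc\Delta$. The pairs of points identified by $g$ are those over the nodes of the curve $C\subset Y$, and the pairs in a common fibre of $\varphi$. A transposition inside a fibre is odd both on the latter pairs and on $\Delta$. An exchange of two fibres of degree $a_j$ is even on the pairs and has sign $(-1)^{a_j}$ on $\Delta$. Hence $\mu(g)\disc\Delta=\mu(C)\prod_j(\disc A_j)^{a_j}$ modulo squares.
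\end{proof}

\subsection{Nodal configurations}

\begin{lemma}\label{lem:transv}
Let $C$ be a general member of a component of the space of rational curves on a surface $X$. If $C$ is nodal and $-K_X\cdot C\ge3$, then $C$ meets any fixed reduced curve transversally, at smooth points of both.
\end{lemma}
\begin{proof}
The normal bundle has degree at least 1, so its sections separate all subschemes of length 2. Hence the map from the universal curve to $\P(T_X)$ is smooth, and so is the map from the universal node to $X$. The claim follows by counting dimensions.
\end{proof}

\begin{prop}\label{prop:nodal}
If at most seven geometric points have multiplicity greater than 2, then general configurations of type $\tau$ are nodal in every characteristic.
\end{prop}
\begin{proof}
Let $X$ be the blow-up of $\P^2$ at generic points. By \eqref{eq:dim} and deformation theory, each component of the space of rational curves of anticanonical degree $m$ on $X$ has dimension $m-1$. We first note:

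$(*)$ \emph{Let $X'\to X$ be a blow-up at generic points. A general member of a component on $X'$ which is not contracted in $X$, and has multiplicity at most 2 at these points, maps to a general member of a component on $X$.}

Indeed, suppose that there are $s_1$ simple and $s_2$ double points, and that the image has degree $m$. Letting these points vary gives a family of dimension $(m-s_1-2s_2-1)+2s_1+2s_2=m-1+s_1$. Forgetting the points has fibres of dimension at most $s_1$. This proves $(*)$.

Next we show that general members are nodal when $X$ is the blow-up at $s\le7$ generic points, by induction on $s$ and then on $m$. The case $s=0$ was seen above. Let $C$ be a general member. If $C$ meets an exceptional curve with multiplicity at most 2, we conclude by $(*)$. For $s\ge3$, Cremona transformations extend this to any $(-1)$-curve. In the remaining cases $m\ge6$. For $s\ge3$ this holds because $C+3K_X$ is nef and $K_X^2\ge2$. For $s\le2$ it holds because $m\ge2\,C\cdot L\ge6$.

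The curves of the component through $m-2$ generic points move in a family. By bend and break, they degenerate to a reducible or non-reduced sum of rational curves. By \eqref{eq:dim}, this sum is $C_1+C_2$, where $C_i$ has degree $m_i$ and contains exactly $m_i-1$ of the points. So $C_1$ and $C_2$ are independent general members of their components, and they are nodal by induction. One of them has degree at least 3, so $C_1\cup C_2$ is nodal by Lemma \ref{lem:transv}. Being nodal is an open condition, hence $C$ is nodal.

Finally let $X$ be the blow-up at the points of multiplicity at least 3. By $(*)$, the curves of class $D$ on $Y$ map to general, hence nodal, curves $C$ on $X$. Let $E'$ be an exceptional curve of $X$. Since $C\cdot E'\ge3$, the curve $C$ is not a $(-1)$-curve, so it is nef. As $-K_X-E'$ is effective, we get $-K_X\cdot C\ge3$. So $C$ is transverse to $E'$ by Lemma \ref{lem:transv}.
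\end{proof}

\section{Quadratic counts as Witt invariants}\label{sec:inv}

\subsection{Absence of residues}
The first step below is an algebraic counterpart of the boundary sign computations of Solomon \cite{Sol} and Cho \cite{Cho}. The last step follows the description of Euler numbers by Koszul complexes in \cite{BaW}.

\begin{prop}\label{prop:unr}
Let $\kappa$ be a field of characteristic 0, and $Z$ a configuration over $R=\kappa[[s]]$ which is admissible over $K=\kappa((s))$. Assume that every rational curve on the geometric special fibre of $Y$ has non-negative anticanonical degree. Then $Q(Z_K)$ lies in $\W(R)$.
\end{prop}
\begin{proof}
For $d\le2$ the count is $0$ or $\lra1$, so assume $d\ge3$. Let $\Mbar=\Mbar_0(Y,D)$ over $R$, with generic fibre $M$ and universal map $f\colon C\to Y$. Write $\lambda$ for the determinant of cohomology along $C$, and write line bundles additively.

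\emph{Step 1: an orientation on $\Mbar$.} Let $\mathfrak M$ be the stack of prestable curves of genus 0. The determinant of the virtual tangent bundle of $\Mbar$ is
\[
\Theta=\lambda(f^*T_Y)+\det T_{\mathfrak M}.
\]
We have $\det T_{\mathfrak M}=2\partial$, where $\partial$ is the boundary divisor. Indeed $\partial$ generates the Picard group, and the automorphisms of a curve with one node act on $\det T_{\mathfrak M}$ by twice the weight of the smoothing parameter.

Let $\rho\colon Y\to\P^2$ be the blow-up map, $H=f^*L$ and $F=-f^*K_Y$, so that $f^*E=3H-F$. The Euler sequence and the exact sequence $0\to T_Y\to\rho^*T\to\cO_E(-K_Y)\to0$ give
\begin{equation}\label{eq:lambda}
\Theta\cong3\lambda(H)-\lambda(F)+\lambda(2F-3H)+\det T_{\mathfrak M}.
\end{equation}
The Deligne pairing $\lra{G,G'}=\lambda(G+G')-\lambda(G)-\lambda(G')$ is functorially biadditive \cite{Del}. Hence $\lambda(eG)\cong e\lambda(G)+\binom e2\lra{G,G}$ for $e\in\Z$, and \eqref{eq:lambda} becomes
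\[
\Theta\cong2\lambda(F)+6\lra{H,H-F}+2\partial+\lambda(-F).
\]
By hypothesis, on each geometric fibre $F$ has degree 1 on one component and degree 0 on the others. So $-F$ has no cohomology and $\lambda(-F)$ is canonically trivial. This orients $\Theta$. The orientation of the right hand side of \eqref{eq:lambda} is functorial in $(C,H,F)$.

\emph{Step 2: comparison with Proposition \ref{prop:or}.} On $\cN$ put $H=g^*L$ and $F=3H-\Delta$. We have
\[
\det T_\cN=3\lambda(H)+\det T_{\mathfrak M}+\lambda(\cO_\Delta(\Delta)).
\]
The determinant of the direct image of a rank 2 bundle on $\Delta$ depends only on the determinant of the bundle, compatibly with exact sequences. So $\lambda(g^*T|_\Delta)\cong\lambda(\cO_\Delta(\Delta))+\lambda(F|_\Delta)$, and $-\Omega$ is isomorphic to the right hand side of \eqref{eq:lambda}.

On $M$, this is the canonical isomorphism $-\omega_M\cong\Theta$. Indeed, linearizing \eqref{eq:eq} computes the deformations and obstructions $H^*(f^*T_Y)$ through the resolution
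\[
0\to T_Y\to\rho^*T\oplus\cO_E(E)\to\rho^*T|_E\to0,
\]
and $\rho^*T|_E$ is an extension of $\cO_E(-K_Y)$ by $\cO_E(E)$.

Thus the orientation of Step 1 on $M$ is pulled back from an orientation of $\Omega$ on $\cN_\Q$. This differs from the orientation of Proposition \ref{prop:or} by a $\mu_2$-torsor. In $\A^{3d+3}$, the triples of binary forms with a common zero have codimension 2, and the covers of degree $e\ge2$ have codimension $(e-1)(3d/e-2)\ge2$. So $\cN_{\overline\Q}$ is simply connected, and the two orientations differ by a constant in $\Q^*$. This constant and the $\disc A_j$ are units of $R$. It therefore suffices to treat the duality pairing on $M$ defined by Step 1.

\emph{Step 3: a unimodular lattice.} Write $Z=\Spec(A\otimes R)$ with $A$ étale over $\kappa$, and choose an affine chart of $\P^2$ containing $Z$. The projections from the points of $Z$ embed $Y$ in $P_R$, where $P=\P^2\times\Res_{A/\kappa}\P^1$. The image is the zero scheme of a transverse section of a bundle $\mathcal V$ which is geometrically a sum of globally generated line bundles.

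Since $P$ is geometrically homogeneous, the stack $\mathbb M$ of genus 0 stable maps to $P$ in the class of $D$ is a smooth proper Deligne--Mumford stack \cite{FP}. Let $c$ be its dimension. Then $i\colon\Mbar\hookrightarrow\mathbb M_R$ is the zero scheme of a section of the rank $c$ bundle $\mathbb V=H^0(C,f^*\mathcal V)$. The normal sequence of $Y\subset P_R$ identifies $i^*(\omega_{\mathbb M}\otimes\det\mathbb V)$ with $-\Theta$. The Koszul complex $\mathcal K=\bigwedge^\bullet\mathbb V^\vee$ is exact outside $\Mbar$, and multiplication gives a perfect pairing $\mathcal K\otimes\mathcal K\to\mathcal K\to\det\mathbb V^\vee[c]$.

Square roots of units lift uniquely in henselian local rings containing $1/2$. So the square root of $-\Theta$ lifts, on the étale site, to an invertible $i^{-1}\cO$-module $\widetilde\cL$ with square $i^{-1}(\omega_{\mathbb M}\otimes\det\mathbb V)$. The complex $\mathcal K'=i_*(i^{-1}\mathcal K\otimes\widetilde\cL)$ is étale locally quasi-isomorphic to $\mathcal K$. It is therefore perfect, and it carries a perfect pairing $\mathcal K'\otimes^{L}\mathcal K'\to\omega_{\mathbb M}[c]$.

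By Serre duality on $\mathbb M$ \cite{Nir}, the perfect complex $G=R\Gamma(\mathcal K')$ is isomorphic to $R\!\operatorname{Hom}_R(G,R)$. Hence the pairing on $H^0(G)$ modulo torsion is unimodular. Over $K$ the Koszul complex resolves $\cO_M$, so $H^0(G)\otimes K$ is the duality pairing on $M$, up to a global sign. This form therefore contains a unimodular lattice.
\end{proof}

\subsection{Witt invariance}

\begin{prop}\label{prop:witt}
Over fields of characteristic 0, the Witt class of $Q(Z)$ depends only on $A_0,\dots,A_r$, and it defines a Witt invariant $q_\tau$. The value of $q_\tau$ on split algebras is an integer.
\end{prop}
\begin{proof}
Let $A=\prod A_j$ and consider the affine space $S=\Res_{A/k}\A^2$. Outside codimension 2, its points are configurations. By Lemma \ref{lem:pos}(3) and Proposition \ref{prop:unr}, the count at the generic point of $S$ is unramified in codimension 1. So it comes from a unique class $q_\tau(A_0,\dots,A_r)\in\W(k)$, compatibly with extensions of $k$. Lemma \ref{lem:spec}, applied to the admissible locus in $\Res_{A/k}\P^2$, shows that every admissible configuration gives this class.

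Now take $k=\Q$ and $A$ split, so that $S$ is an affine space over $\Z$ with coordinates $x$. For every prime $p$, including $2$, the generic configuration modulo $p$ is admissible. So $Q$ is unimodular over $\Z[x]_{(p)}$. The second residue of $q_\tau$ at $p$ therefore vanishes in $\W(\mathbb F_p(x))$, hence in $\W(\mathbb F_p)$. We conclude by the exact sequence $0\to\Z\to\W(\Q)\to\bigoplus_p\W(\mathbb F_p)$ of \cite[IV.2]{MH}.
\end{proof}

\section{The Abramovich--Bertram formula}\label{sec:AB}

Let $k$ have characteristic 0 and let $a\ge1$. Fix $d$, and fix the algebras and multiplicities of a set of points $Z'$ of total multiplicity $n-2a$. Write $q_a(\E_\delta)$ for the invariant obtained by adding $\Spec\E_\delta$ with multiplicity $a$. Write $q_{b,c}$ for the one obtained by adding two rational points with multiplicities $b$ and $c$, where a point of multiplicity 0 is omitted. For del Pezzo surfaces, under suitable hypotheses, the following formula is due to Brugallé and Wickelgren \cite{BW}.

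\begin{thm}\label{thm:AB}
One has
\[
q_a(\E_\delta)=q_{a,a}+(2-\Tr\E_\delta)\sum_{j=1}^a(-1)^jq_{a+j,a-j}.
\]
\end{thm}
\begin{proof}
After a purely transcendental extension of $k$, we take $Z'$ generic in the affine plane with coordinates $x,y$. Over $K=k((s))$ we add the points $(\pm s\sqrt\delta,0)$, with multiplicities $a\pm j$. Here either $j=0$, or $\delta$ is replaced by 1. These problems compute the terms of the formula, and they are admissible by Lemma \ref{lem:pos}(1).

\emph{Step 1: localization.} Let $\cN'$ be the étale space over $\cN_k$ of decompositions $\Delta=\Delta'\sqcup\Gamma$ together with a map $\varphi\colon\Delta'\to Z'$ of the prescribed degrees. Let $\Sigma\subset\cN'$ be defined by
\[
g|_{\Delta'}=\varphi,\qquad y|_\Gamma=0,\qquad x^2|_\Gamma=0.
\]
Let $Y_0$ be the blow-up of $\P^2$ at $Z'$, the origin, and the infinitely near point in the direction of the $x$-axis. At a point of $\Sigma$, the strict transform of the curve in $Y_0$ has anticanonical degree at most $3d-n=1$. By Lemma \ref{lem:pos}(2) equality holds, so $g$ determines $\Delta$. By \eqref{eq:dim}, the set $\Sigma$ is finite.

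Every solution of each problem specializes to a point of $\Sigma$ as $s\to0$. To see this, extend scalars and blow up the two sections one after the other. This gives a smooth family with special fibre $Y_0$. By Lemma \ref{lem:pos}(2), the limit stable map has one component of anticanonical degree 1, which is birational onto its image. All other components are contracted in $\P^2$. So $(g,\Delta)$ has a limit in $\cN$. The divisors $\Delta'$ and $\Gamma$ stay disjoint because their images do.

It now suffices to prove the formula for the contributions of each point $\xi\in\Sigma$. Since transfers are $\W(k)$-linear, we may assume that $\xi$ is rational.

\emph{Step 2: perturbation.} Choose coordinates $z$ on $\cN'$ at $\xi$ and a coordinate $t$ on the curve. Then $\Gamma$ is the zero scheme of a monic polynomial $e(z)$ in $t$, of degree $2a$. Write the equations $g|_{\Delta'}=\varphi$ and $y|_\Gamma=0$ as $\Phi(z)=0$, and let $P(z)$ be the remainder of $x\circ g$ modulo $e(z)$.

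A solution is a point $z$ with a decomposition $\Gamma=\Gamma_+\sqcup\Gamma_-$, of degrees $a\pm j$, such that $\Phi=0$ and $P=s\epsilon$. Here $\epsilon\in\cO_\Gamma$ equals $\pm\sqrt\delta$ on $\Gamma_\pm$. In $k[[z]]$ the orientation is given by a constant modulo squares. So, up to a rank one factor common to all the problems, the contribution of $\xi$ is $\lra{\delta^a}$ times the sum of the local degrees of $(\Phi,P-s\epsilon)$.

We claim that this sum may be computed with the equations
\begin{equation}\label{eq:pert}
\Phi-v=0,\qquad P-w-s\epsilon=0
\end{equation}
over $k'((s))$, where $v,w$ are $2n$ new parameters and $k'$ is the fraction field of $k[[v,w]]$. Consider the system
\[
\Phi=v,\qquad e_+e_-=e,\qquad P-w\equiv\pm s\sqrt\delta\pmod{e_\pm}.
\]
Its unknowns are the formal coordinates $z$ and monic polynomials $e_\pm$ of degrees $a\pm j$, conjugate over $\E_\delta$ in the twisted problem. For $s=v=w=0$ it implies $e\mid P^2$, hence $z=\xi$. So it defines a finite flat complete intersection over $k[[s,v,w]]$, whose Scheja--Storch form is extended from $k$.

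Where $s\neq0$, the polynomials $e_\pm$ are coprime and the system is equivalent to \eqref{eq:pert}. The two forms differ by the Jacobian of $(e_+,e_-)\mapsto e_+e_-$ and by the determinant of $\cO_\Gamma\to\cO_{\Gamma_+}\times\cO_{\Gamma_-}$. Both are constant multiples of the resultant of $e_+$ and $e_-$, so their product is a constant times a square. Thus the sums of local degrees for $v=w=0$ and for generic $(v,w)$ come from the same element of $\W(k)$. This proves the claim, since $\W(k)$ injects into $\W(k'((s)))$.

\emph{Step 3: the perturbed solutions.} As $s\to0$, the solutions of \eqref{eq:pert} tend to points $z_0$ where $\Phi=v$ and $(e,P-w)$ lies in
\[
\Lambda=\{(e,P)\in\A^{2a}\times\A^{2a}:\ e\mid P^2\}.
\]
The part of $\Lambda$ where $e$ has roots of multiplicities $m_i$ has dimension $\sum(1+\lfloor m_i/2\rfloor)$. This is at most $2a$, with equality exactly when all $m_i\le2$. The map $z\mapsto e(z)$ is smooth, so $(z,v,w)\mapsto(\Phi-v,e,P-w)$ is smooth. By generic smoothness, $z_0$ maps to a general point of a $2a$-dimensional component of $\{0\}\times\Lambda$, and the intersection is transverse.

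Thus $e(z_0)=h^2b$, with $hb$ squarefree and $\deg b=2l$, and $P-w$ has simple zeros at the roots of $h$. Let $k_1$ be the residue field of $z_0$, and $B=k_1[t]/(b)$. Near $z_0$ and over $\overline{k_1}$, write
\[
e=\prod_{i=1}^{a-l}\big((t-c_i)^2-\gamma_i\big)\prod_{\nu=1}^{2l}(t-t_\nu).
\]
Let $\alpha_i+\sigma_i(t-c_i)$ be the remainder of $P-w$ modulo the $i$-th quadratic factor, and $p_\nu$ its value at $t_\nu$. The $\sigma_i$ are units, and $\Lambda$ is given by $\alpha_i=\gamma_i=p_\nu=0$. By transversality, $(\Phi-v,\alpha_i,\gamma_i,p_\nu)$ are coordinates at $z_0$.

Since $\sigma_i\ne0$, each quadratic factor has one root $c_i+r_i$ in $\Gamma_+$ and the other in $\Gamma_-$, where $r_i^2=\gamma_i$. So \eqref{eq:pert} reads
\[
\Phi=v,\qquad\alpha_i=0,\qquad\sigma_i-\frac{s\sqrt\delta}{r_i}=0,\qquad p_\nu=\pm s\sqrt\delta.
\]
There is exactly one solution over $\overline{k_1}[[s]]$ for each choice of the $2l$ signs with $l+j$ plus signs. At such a solution
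\[
d\Big(\sigma_i-\frac{s\sqrt\delta}{r_i}\Big)=d\sigma_i+\frac{\sigma_i^3}{2\delta s^2}\,d\gamma_i.
\]
So the Jacobian of \eqref{eq:pert} is $u\,(\delta s^2)^{l-a}(1+O(s))$, where $u\ne0$ depends neither on $\delta$, nor on $j$, nor on the signs. Since the Galois group permutes the solutions, $u$ lies in $k_1$.

Including the factor $\lra{\delta^a}$, the point $z_0$ contributes the transfer of $\lra{u\delta^l}\Tr(B_\delta)$ to $q_a(\E_\delta)$. It contributes the transfer of $\lra u\Tr(B^{(l+j)})$ to $q_{a+j,a-j}$. The theorem now follows from Lemma \ref{lem:binom}.
\end{proof}

\section{Quadratic counts and Welschinger--Witt invariants}\label{sec:proof}

\subsection{Real values}

\begin{prop}\label{prop:real}
For an admissible real configuration $Z$, the signature of $Q(Z)$ is $\Wel_Y(D)$.
\end{prop}
\begin{proof}
If $Z$ is nodal, the complex structure of $Y$ is regular and the claim is Proposition \ref{prop:enum}: the mass of a real curve is its Welschinger sign. In general we perturb the complex structure.

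Consider real almost complex structures $J$ on $\P^2(\C)$ which are close to the standard structure $J_0$ and equal to it near $Z$. They lift to $Y(\C)$. By admissibility and Gromov compactness, every $J$-holomorphic genus 0 stable map of class $D$ is close to a point of $M(\C)$. So it is simple and meets the open set where $J$ is free to vary. Hence, for a generic such structure $J_1$, the curves are regular, nodal and transverse to $E$, and their signed count is $\Wel_Y(D)$.

Non-real points of $M$ contribute 0 to the signature and have no real curves nearby. Fix $\xi\in M(\R)$ and a short path $(J_u)$ from $J_0$ to $J_1$. Since $H^1(g^*T)=0$, the real pairs $(g,\Delta)$ near $\xi$ with $g$ a $J_u$-holomorphic curve form a trivial family of manifolds. The orientation of Proposition \ref{prop:or} extends over this family. As $g$ is holomorphic near $\Delta$, the equations \eqref{eq:eq} still make sense, and their degree on a small ball around $\xi$ is independent of $u$. For $u=0$ it is the signature of the local form at $\xi$ \cite{EL}. For $u=1$ it is the sum of the signs of $\Jac$ at the real $J_1$-curves near $\xi$.

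The sign of $\Jac$ is that of $\mu(g)\disc\Delta$ for $J_0$, by construction. The same then holds for $J_1$. To see this, join a triple $(J_1,g,\Delta)$ to a triple with $J=J_0$ by a generic path along which $\Delta$ stays reduced. Since $N_g(-\Delta)$ has degree $-1$, the Jacobian vanishes only where $g$ acquires an ordinary real cusp. There both its sign and the Welschinger sign $\mu(g)$ change, and $\mu(g)$ changes nowhere else. This is the wall-crossing analysis of \cite[Section 2]{Wel}; see also \cite{Sol}.

The computation in the proof of Proposition \ref{prop:enum} now shows that the signature of $Q(Z)$ is the sum of the Welschinger signs of the $J_1$-curves on $Y$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
We first show that $q_\tau=\V_\tau$ in characteristic 0. By Serre's theorem, it suffices to consider multiquadratic algebras. Theorem \ref{thm:AB} removes the quadratic factors one at a time, and the values on split algebras are integers by Proposition \ref{prop:witt}. So $q_\tau$ is an integer polynomial of degree at most 1 in each $t_i$. The same is true of $\V_\tau$. By Proposition \ref{prop:real}, the two polynomials agree whenever all $t_i\in\{0,2\}$. Hence they are equal.

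Now let $S$ be the $\Z$-scheme of all admissible configurations of type $\tau$. It is regular and integral, and its generic point has characteristic 0. Both $Q$ and the trace forms in \eqref{eq:VW} are forms on $S$. The equality holds at the generic point, hence at every point by Lemma \ref{lem:spec}. The rank of $Q$ is constant on $S$. Over $\C$ it is the length of a moduli space of the expected dimension 0, which is $N_\tau$. \qed

\subsection{Proof of Corollary \ref{cor:dP}}
Omit the points of multiplicity 0, on which Welschinger invariants do not depend. Let $K$ be the function field of $\Res_{A_0/k}\P^2$, which is purely transcendental over $k$. The blown-up points together with the generic $A_0$-point form an admissible configuration over $K$, by Lemma \ref{lem:pos}(1). Theorem \ref{thm:main} gives the first assertion.

In the setting of \cite[Conjecture 1.2]{BRW}, the surface has degree at least 3 and the characteristic is not 2 or 3. The curves through the generic $A_0$-point are then nodal \cite[Corollary 3.15]{KLSW2}, and the image in $\W(K)$ of the quadratic Gromov--Witten invariant is the sum \eqref{eq:sum} \cite{KLSW1}. If $-K_X\cdot D_X\ge3$, the curves are transverse to the exceptional curves by Lemma \ref{lem:transv}. Otherwise they are lines, or general members of a pencil of conics, in the anticanonical embedding. Transversality is then clear, because such a pencil has degree at most 2 on a line. So the configuration is nodal, and we conclude by Proposition \ref{prop:enum} and the injectivity of $\W(k)\to\W(K)$. \qed

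\section{The case of characteristic 2}\label{sec:two}

We apply Theorem \ref{thm:main} to a lift of the configuration to characteristic 0. Takeuchi \cite{Tak} uses lifts in a similar way to define Arf invariants of isolated singularities.

\subsection{Lifting quadratic forms}
Let $k$ have characteristic 2. Let $R$ be a Cohen ring of $k$, that is, a complete discrete valuation ring with uniformizer 2 and residue field $k$. Let $K$ be its fraction field. A nonsingular quadratic form over $k$ lifts to $R$, uniquely up to isometry because orthogonal groups in even dimension are smooth. This defines a homomorphism $\iota\colon\W_q(k)\to\W(K)$, where $\sum a_ix_i^2$ has class $\sum\lra{a_i}$. Its image is killed by 2, as $\W_q(k)$ is. The first item below is a form of Springer's theorem; compare \cite{ET}.

\begin{lemma}\label{lem:springer}
The following statements hold.
\begin{enumerate}
\item The map $(q_1,q_2)\mapsto\iota(q_1)+\lra2\iota(q_2)$ is injective.
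\item If $A$ is a finite étale $R$-algebra of degree $m$, then $\Tr(A_K)=m+\lra2\iota(\Tr_2A_k)$.
\item One has $4=\iota[1,1]+\lra2\iota[1,1]$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Take anisotropic representatives and lift them. Suppose that $q_1(x)+2q_2(y)=0$ with $(x,y)$ primitive. Then $x\equiv0\pmod 2$, so $4$ divides $q_1(x)$, and so $y\equiv0\pmod2$. This is a contradiction. Hence $q_1\perp2q_2$ is anisotropic.

(2) We may assume that $m$ is even and positive. The second coefficient of the characteristic polynomial is $S_A(x)=(\tr(x)^2-\tr(x^2))/2$. Its polar form has determinant $\pm(m-1)\disc A$, so it is nonsingular over $R$. Let $\theta$ be the trace form on the trace zero part of $A_K$. Then $\Tr(A_K)=\lra m+\theta$ and $S_A=\lra{m(m-1)/2}-\lra2\theta$. Subtracting the split case gives $\iota(\Tr_2A_k)=-\lra2(\Tr(A_K)-m)$, and the sign is irrelevant.

(3) By the proof of (1), the form $[1,1]\perp2[1,1]$ is anisotropic over $\Q_2$. The only anisotropic form of dimension 4 over $\Q_2$ is $\lra{1,1,1,1}$.
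\end{proof}

\subsection{Proof of Theorem \ref{thm:two}}
The space of configurations is smooth over $\Z$, so $Z$ lifts to $R$. The lift is nodal, since this is an open condition. The algebras $B_Z$ and $\widetilde B_Z$ lift with it to finite étale $R$-algebras $B$ and $\widetilde B$.

Let $\nu=\tr_{B_Z/k}\circ\Nm_{\widetilde B_Z/B_Z}$. Over $K$, the norm form of $\widetilde B$ is $\lra{1,-\mu}$, where $\mu$ is the mass. By Proposition \ref{prop:enum}, we get $\iota(\nu)=\Tr(B_K)-Q(Z_K)$. Lemma \ref{lem:springer}(2) then gives
\begin{align*}
Q(Z_K)&=N_\tau+\iota(\nu)+\lra2\iota(\Tr_2B_Z),\\
\V_\tau(A_{0,K},\dots,A_{r,K})&=w_\tau+\lra2\iota\Big(\sum_\bi c_\bi\Tr_2A^{(\bi)}\Big).
\end{align*}
These classes are equal by Theorem \ref{thm:main}. Therefore
\begin{equation}\label{eq:split}
N_\tau-w_\tau=\iota(\nu)+\lra2\iota\Big(\Tr_2B_Z+\sum_\bi c_\bi\Tr_2A^{(\bi)}\Big)\in\W(K).
\end{equation}
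Apply this first over $\overline k$, where the right hand side vanishes. The order of $\lra1$ in $\W(K)$ divides 8, and it exceeds 2 because $-1$ is not a square in $K$. So 4 divides $N_\tau-w_\tau$.

Back over $k$, rewrite the left hand side of \eqref{eq:split} using Lemma \ref{lem:springer}(3). By Lemma \ref{lem:springer}(1), the identity separates into the two identities of the theorem. \qed

\begin{cor}
Let $Z$ be a nodal configuration of type $\tau$ over $\mathbb F_{2^f}$, and put $\epsilon=f(N_\tau-w_\tau)/4$.
\begin{enumerate}
\item Counted up to Galois conjugation, the number of nodes of the curves in $Y$ whose two branches are conjugate over the residue field of the node is congruent to $\epsilon$ modulo 2.
\item If all points of $Z$ are rational, the number of Galois orbits of curves is congruent to $N_\tau+\epsilon$ modulo 2.
\end{enumerate}
\end{cor}
\begin{proof}
Apply $\iota$ to the two identities and take signed discriminants. That of $\iota[1,1]$ is $-3$, which is a square in $K$ exactly when $f$ is even. That of $\iota(\nu)$ is the discriminant of the algebra of all branches at all nodes. That of $\iota(\Tr_2B_Z)$ is the discriminant of $B$. Each of these two is a square exactly when Frobenius permutes the corresponding geometric points evenly.
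\end{proof}

\begin{exa}
For cubics through 8 points we have $\V_\tau=\Tr(A)$, $N_\tau=12$ and $w_\tau=8$. For quartics through 11 points, the formula $\V_\tau=8\beta_1+2\beta_2+\beta_3$ of \cite{BRW} becomes
\[
\V_\tau=\Tr(A^{(3)})+\Tr(A^{(2)})+3\Tr(A)-13,
\]
with $N_\tau=620$ and $w_\tau=240$. In both cases $(N_\tau-w_\tau)/4$ is odd. So, for nodal configurations in characteristic 2,
\begin{align*}
\Tr_2(B_Z)&=[1,1]+\Tr_2(A)&&\text{for the 12 cubics},\\
\Tr_2(B_Z)&=[1,1]+\Tr_2(A)+\Tr_2(A^{(2)})+\Tr_2(A^{(3)})&&\text{for the 620 quartics}.
\end{align*}
In particular, over $\mathbb F_{2^f}$ with $f$ odd, these curves through a nodal configuration of rational points are never all defined over the ground field, and at least one of their nodes has conjugate branches.
\end{exa}

\end{document}
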